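\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{maintheorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newcommand{\mn}{\mathcal M_n}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cO}{\mathcal O}
\newcommand{\cK}{\mathcal K}
\newcommand{\cT}{\mathcal T}
\newcommand{\cI}{\mathcal I}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cC}{\mathcal C}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fa}{\mathfrak a}
\newcommand{\op}{\mathrm{op}}
\newcommand{\ii}{\mathrm i}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Almost Every Large Doubly Stochastic Matrix is Unistochastic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
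A doubly stochastic matrix is unistochastic if its entries are the squared moduli of the entries of a unitary matrix. We prove that the proportion of the Birkhoff polytope which is not unistochastic tends to zero faster than any power of $n$. We also show that the uniform measure on the polytope and the law of the squared moduli of a Haar unitary matrix have the same very rare events, up to perturbations of size $\exp(-n^c)$.
\end{abstract}
\maketitle

Squaring the moduli of the entries of a unitary matrix produces a doubly stochastic matrix. The matrices which arise in this way are called \emph{unistochastic}. Multiplying rows and columns by phases does not affect the moduli, so an $n\times n$ unitary matrix has $(n-1)^2$ effective parameters. This is exactly the dimension of the Birkhoff polytope $\mn$ of doubly stochastic matrices. To lift a point of $\mn$ one must therefore solve as many real equations as there are unknowns, and counting dimensions does not predict whether this is usually possible. For $n=3$ it is possible on about three quarters of the polytope. Our main result settles the question for large $n$.

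\begin{maintheorem}\label{t:main}
Let $X$ be uniform on $\mn$. For every $q>0$ and all sufficiently large $n$,
\[
P(X\text{ is unistochastic})\geq 1-n^{-q}.
\]
\end{maintheorem}

Let $X^u$ be the matrix of squared moduli of a Haar unitary matrix. Chatterjee, Diaconis and Sly~\cite{CDS} showed that small blocks of $nX$ resemble independent exponentials, as do those of $nX^u$. They recorded a suggestion of Peres that the two models are closely related. They found that the laws differ, but expected them to have many properties in common. The next theorem confirms this for every stable property that holds with very high probability. Write $E^\delta$ for the $\delta$-neighborhood of $E$.

\begin{maintheorem}\label{t:compare}
There are $c,C>0$ such that, with $\delta=\exp(-n^c)$, for large $n$ and every Borel set $E\subset\mn$,
\[
P(X\in E)\leq n^CP(X^u\in E^\delta)^{1/2}+\delta,\qquad
P(X^u\in E)\leq n^CP(X\in E^\delta)^{1/2}+\delta .
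\]
\end{maintheorem}

In particular $X$ is usually within $\delta$ of a unistochastic matrix. To get an exact solution we need the equations to be nondegenerate. Let $\varsigma$ be the smallest singular value of the differential of the map $U(n)\to\mn$, regarded as a map onto the tangent space of $\mn$, at a Haar distributed point.

\begin{maintheorem}\label{t:singular}
For all $a,q>0$ and large $n$ we have $P(\varsigma\leq\exp(-n^a))\leq n^{-q}$.
\end{maintheorem}

Section~\ref{s:back} gives background. In Section~\ref{s:hide} a Stein identity shows that the moduli of a Haar matrix are nearly uniform if they carry little information about its phases. Sections~\ref{s:angles} and~\ref{s:macro} bound this information on the scale $n^2$. In Section~\ref{s:descent} we feed that bound back into the Stein identity repeatedly, and prove Theorem~\ref{t:compare}. Theorems~\ref{t:singular} and~\ref{t:main} are proved in Section~\ref{s:exact}.

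\section{Background}\label{s:back}

\subsection{Unistochastic matrices}
The problem of describing the unistochastic part of $\mn$ arises in scattering theory, particle physics and the quantization of Markov chains; see~\cite{BEKTZ}. For $n=3$ it reduces to a triangle inequality~\cite{AP}. The relative volume in that case, about $0.752$, was estimated in~\cite{BEKTZ} and computed exactly by Dunkl and \.Zyczkowski~\cite{DZ}. For general $n$, Karabegov~\cite{Kar} proved that $\varsigma>0$ almost surely, so the volume is positive; see also~\cite{TZ}. We have not found an asymptotic result for this volume in the literature. Nechita, Ouyang and Szczepanek~\cite{NOS} showed that one obtains a dense subset of $\mn$ if entries are replaced by blocks of unbounded size.

\subsection{Stein kernels and Bayesian inference}
We borrow several ideas. Formula~\eqref{e:score} is the one behind the HSI inequality of Ledoux, Nourdin and Peccati~\cite{LNP}, and we combine it with F\"ollmer's time reversal~\cite{Fol}. Section~\ref{s:macro} bounds a mutual information by the area under the error curve of an algorithm, as in~\cite{MMU,GSV}. The algorithm has the form of those in~\cite{MP,RSF}. Its analysis uses graph matrices~\cite{AMP}, in the spirit of~\cite{GJKP,SW}. The information carried by the moduli of a single vector in a random subspace was studied in~\cite{DMM}.

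\subsection{Conventions}
Put $N=n^2$. From now on $U$ is $\sqrt n$ times a Haar unitary matrix. Lipschitz functions of $U$ have Gaussian tails with an absolute constant~\cite{AGZ}. We write $\|\cdot\|$ for the Hilbert--Schmidt norm, $\langle A,B\rangle=\Re\tr A^*B$, $\circ$ for the entrywise product, $|A|^2=A\circ\bar A$, and $J$ for the matrix of ones. The letter $G$ denotes a matrix of independent standard complex Gaussians, and $\gamma$ is its law.

Fix a small $\kappa>0$. Constants $c,C$ in exponents do not depend on it. An event holds \emph{with overwhelming probability} (w.o.p.) if it fails with probability at most $\exp(-n^{\kappa-o(1)})$. Suppose a variable with polynomially bounded second moment is at most $K$ w.o.p. By the Cauchy--Schwarz and Markov inequalities, its conditional expectations, and its averages over a parameter, are at most $K+n^{-10}$ w.o.p. We use this without comment. Each use costs a constant factor in the exponent, and only $O(\log\log n)$ uses are nested.

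\section{Hiding the Phases}\label{s:hide}

\subsection{The model}
We need a family of models. Partition the rows into \emph{blocks}, which are singletons except for at most $n^{0.9}$ pairs. A \emph{site} is the intersection of a block and a column. Let $\Omega$ be constant on each site, with independent values uniform on the unit circle.

A \emph{mark} at a site is a point $y$ of the circle drawn with density $1+\frac12\Re(\bar y\Omega)$, so that $E[y\mid\Omega]=\Omega/4$. Each site receives a Poisson number of marks with mean $p$, the \emph{intensity}. In addition, $r\leq40$ times we pick a singleton row, called \emph{special}, and add one mark to each of its entries. Let $\cY$ be the collection of marks. It is independent of $U$.

We also release the constraints on row and column norms. Let $A$ be block diagonal, with independent blocks $A_b$ of density proportional to $|\det A_b|^{2n}e^{-n\|A_b\|^2}$. Let $D$ be complex diagonal of determinant one, with density proportional to $e^{-n\|D\|^2}$. Both densities are with respect to Haar measure on the group in question. Set
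\[
Z=\Omega\circ(AUD),\qquad AA^*=I+\alpha,\quad D^*D=I+\beta,\qquad \Gamma\xi=(I+\alpha)\xi(I+\beta).
\]
Absorbing unitary factors into $U$, we have $Z=gV$ with $V=\Omega\circ U$ and $g=\Gamma^{1/2}$. Let $\nu$ be the law of $g$. The $\alpha_b$ and $\beta_j$ fluctuate like Gaussians of size $n^{-1/2}$, and w.o.p.
\begin{equation}\label{e:scalings}
\|\alpha\|_\op,\|\beta\|_\op\leq n^{\kappa-1/2},\qquad
\|\alpha\|^2+\|\beta\|^2+n\|\alpha^2\|^2+n\|\beta^2\|^2+|\tr\beta|\lesssim1 .
\end{equation}

The matrix $V$ lies in the set $\Sigma$ on which each block of rows has $V_bV_b^*=nI$ and each column has squared norm $n$. Let $\sigma$ be Lebesgue measure conditioned on these equations. If there are no pairs then $|V|^2/n$ is uniform on $\mn$ under $\sigma$. Call $V\in\Sigma$ \emph{regular} if
\[
\max|V_{ij}|^2\leq n^{2\kappa},\qquad \sum|V_{ij}|^4\leq3N,\qquad \||V|^2-J\|_\op\leq n^{0.9},
\]
and $|\sum_j|V_{ij}V_{kj}|^2-n|\leq n^{0.6}$ for each pair $\{i,k\}$. By concentration, $\Omega\circ U$ is regular w.o.p., with room to spare. When there are no pairs the same is true under $\sigma$. Indeed, by~\cite[Lemmas 3.3 and 2.1]{CDS}, a row of $X$ has bounded density on the simplex, and the $(n-1)\times(n-1)$ corner of $nX$ has density at most $n^{4n}$ with respect to independent exponentials. The first fact bounds the entries, and then the second, with Hoeffding's inequality and a net, gives the other conditions.

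Call $(g,V)$ \emph{$h$-good} if $V$ is regular, \eqref{e:scalings} holds and $|\langle\alpha V\beta,V\rangle|\leq h$. For regular $V$ the last quantity has bounded second moment under $\nu$, and is at most $n^{C\kappa}$ w.o.p.

\begin{lemma}\label{l:decomp}
If $(g,V)$ is $h$-good, every $Z'$ within $n^{-C}$ of $gV$ can be written uniquely as $g'V'$ with $V'\in\Sigma$, and $(g',V')$ is an $n^C$-Lipschitz function of $Z'$. There is $c_n>0$ such that in these coordinates $d\gamma=c_ne^{O(1+h)}\,d\nu\,d\sigma$ on the $h$-good pairs.
\end{lemma}

\begin{proof}
For block diagonal Hermitian $a$ and real traceless diagonal $b$, the function $\|e^aVe^b\|^2-2n\tr a$ is convex along rays and critical at $0$. Up to a constant its Hessian there is
\[
\|a\|^2+\|b\|^2+2\langle aVb,V\rangle/n .
\]
For regular $V$ the last term has operator norm $o(1)$ and Hilbert--Schmidt norm $O(1)$. So this form is positive definite, with determinant of order one. Convexity gives uniqueness and the inverse function theorem gives the Lipschitz bound. The same determinant is, up to a constant, the Jacobian of $(g,V)\mapsto gV$ at $g=I$. By equivariance the Jacobian at other $g$ differs by a factor $\det(I+\alpha)^n$, relative to the invariant measure in $g$. Finally $\|gV\|^2=N+n\tr\alpha+n\tr\beta+\langle\alpha V\beta,V\rangle$, which we compare with the definition of $\nu$.
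\end{proof}

\subsection{A Stein identity}
A \emph{plaquette} $\pi=(i,k;j,l)$ consists of two rows and two columns. It is \emph{proper} if $i,k$ lie in different blocks and $j\neq l$. For a matrix $M$ put $M_\pi=M_{ij}\bar M_{il}M_{kl}\bar M_{kj}$. Given numbers $B_\pi$, define a real-linear operator by
\[
(\cT[B]\xi)_{ij}=\frac1n\sum_{k,l:\ \pi\text{ proper}}B_\pi Z_{il}\bar\xi_{kl}Z_{kj},
\qquad\text{and let}\quad \cT_0\xi=\frac{\tr(Z\xi^*)}{N}Z .
\]

\begin{lemma}\label{l:stein}
Conditionally on $\Omega$, for every smooth compactly supported vector field $F$,
\[
E\langle Z+\mathbf b,F(Z)\rangle=\tfrac12E\tr\big((I-\cK)\nabla F(Z)\big),\qquad
\cK=\cT[\Omega]\Gamma^{-1}+\cT_0+\cE .
\]
Here $\mathbf b$ and $\cE$ are explicit smooth functions of $(Z,\Gamma)$, and w.o.p. $\|\mathbf b\|+\|\cE\|+\|\cK\|_\op\lesssim1$ and $\|\cE\|_\op\leq n^{-1/4}$.
\end{lemma}

\begin{proof}
The projection onto the tangent space at $U$ is $\xi\mapsto\frac12(\xi-U\xi^*U/n)$, and the Laplacian of $U$ is $-U$. Apply the divergence theorem to $V\mapsto g^{-1}F(gV)$. This gives
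\[
E\langle\Gamma^{-1}Z,F\rangle=\tfrac12E\tr\big((I-(\cT[\Omega]+\cT_r+\cT_c-\cT_{rc})\Gamma^{-1})\nabla F\big).
\]
Here $\cT_r,\cT_c,\cT_{rc}$ collect the plaquettes with rows in one block, with equal columns, and with both properties. For these $\Omega_\pi=1$.

On a block of size $d$ we have $n\cT_r=\sum_H(HZ\otimes HZ-\ii HZ\otimes\ii HZ)$, where $H$ runs over an orthonormal basis of Hermitian matrices, so that $\sum H^2=dI$. Integrating by parts in $A_b$, and likewise in $D$ along traceless directions, gives
\begin{align*}
E\langle(\alpha-d/n)Z,F\rangle&=\tfrac12E\tr(\cT_r\nabla F),\\
E\big\langle Z\big(\beta-\tfrac1n\tr\beta-\tfrac{n-1}{N}\big),F\big\rangle&=\tfrac12E\tr((\cT_c-\cT_0)\nabla F).
\end{align*}
Add the three identities. The terms $\alpha Z$ and $Z\beta$ cancel, and what remains of $\mathbf b$ is bounded by~\eqref{e:scalings}. We get $\cE=(\cT_r+\cT_c)(\Gamma^{-1}-I)-\cT_{rc}\Gamma^{-1}$. Thus $\|\cE\|^2\lesssim\|\alpha\|^2+\|\beta\|^2+N^{-1}\sum|Z_{ij}|^4$, and the operator norm bounds are immediate.
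\end{proof}

\subsection{Information and testing}
Run the Ornstein--Uhlenbeck process from $Z$, so that $Z_t$ is distributed as $e^{-t}Z+\sqrt{1-e^{-2t}}\,G$. Let $e^{u_t}$ be the density of $Z_t$ given $\cY$ with respect to $\gamma$, and put $\cI[s,t]=\int_s^t\|\nabla u_v(Z_v)\|^2dv$. The reversed process has drift $-z+\nabla u_t$. By It\^o's formula, $u_s(Z_s)-u_t(Z_t)$ is $\frac12\cI[s,t]$ plus a martingale with quadratic variation $\cI[s,t]$. Hence w.o.p.
\begin{equation}\label{e:ito}
u_s(Z_s)\leq u_t(Z_t)+\cI[s,t]+n^\kappa,\qquad\text{where }u_\infty=0 .
\end{equation}

Let $L=n^{2\kappa}$ and $\tau=e^{-L}$. All estimates below hold equally for $\tau=e^{-4L}$. The main quantities are
\[
\cO=(Z_\tau,\cY),\qquad u=u_\tau(Z_\tau),\qquad B_\pi=E[\Omega_\pi\mid\cO],\qquad Q=\frac1N\sum_{\pi\text{ proper}}|B_\pi|^2 .
\]
Put $\bar\cK=E[\cK\mid\cO]$, and let $G$ be the normalized noise added between times $\tau$ and $t$. Lemma~\ref{l:stein} and Gaussian integration by parts give
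\begin{equation}\label{e:score}
\nabla u_t(Z_t)=-2E\Big[e^{-t}\mathbf b+\frac{e^{-2t}}{\sqrt{1-e^{-2(t-\tau)}}}\,\bar\cK^TG\Bigm|Z_t,\cY\Big].
\end{equation}
The interval $[\tau,\tau+\tau^2]$ is negligible, since $E\|\nabla u_t\|^2\lesssim N/t$ there. So if $\|\bar\cK\|^2\leq K$ w.o.p., then w.o.p.
\begin{equation}\label{e:hsi}
\cI[t,\infty]\lesssim(K+n^\kappa)\log(1/t)\qquad(\tau\leq t\leq\tfrac12).
\end{equation}
By Lemma~\ref{l:decomp}, $\cO$ determines $Z$ and $\Gamma$ to within $\tau^{1/3}$ w.o.p. Therefore, for any $x\geq1$,
\begin{equation}\label{e:weights}
\|\bar\cK\|^2\lesssim1+x^2Q+\sum_{i,j}|Z_{ij}|^2\,\mathbf 1(|Z_{ij}|^2>x).
\end{equation}
In particular, for $K\geq1$,
\begin{equation}\label{e:QtoU}
Q\leq K\text{ w.o.p.}\quad\Longrightarrow\quad u\leq n^{7\kappa}K\text{ w.o.p.}
\end{equation}

Information flows the other way by \emph{testing}. Add fresh marks $\cY'$, and suppose that in the larger model $u'\leq K$ w.o.p., where $K\geq n^\kappa$. The ratio $P(\cY'\mid\cO)/P(\cY'\mid\cY)$ equals $e^{u'-u}$. A likelihood ratio is at least $e^{-n^\kappa}$ w.o.p. Thus w.o.p. $u\leq2K$ and $u'-u\leq2K$. We call $P(\cY'\mid\cY)$ the \emph{reference law}. \emph{An event of reference probability at most $e^{-3K}$ therefore fails w.o.p.} The event may depend on $\cO$ and on independent randomness.

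\section{Small Angles}\label{s:angles}

Put $\rho\xi=U\xi^*U/n$ and $\rho'\xi=\Lambda\circ\bar\xi$, where $\Lambda_{ij}=U_{ij}^2/|U_{ij}|^2$. These reflections are $-1$ on the tangent spaces to the unitary group and to the torus of matrices with the moduli of $U$, respectively. Their product $W=\rho'\rho$ is a unitary operator on $\mathbb C^N$. It is essentially the Berezin transform of~\cite{Kar}.

\begin{lemma}\label{l:angles}
W.o.p., for all $\epsilon>0$, $W$ has $O(N(\epsilon+n^{-1/10}))$ eigenvalues within $\epsilon$ of $1$.
\end{lemma}

\begin{proof}
By the Fej\'er kernel it suffices to show $|\tr W^m|\lesssim mNn^{-1/3}$ for $1\leq m\leq n^{1/10}$. Replace $\Lambda_{ij}$ by $U_{ij}^2/\max(|U_{ij}|^2,1/n)$. This gives a contraction $\tilde W$ which w.o.p. differs from $W$ in rank at most $Nn^{-1/3}$.

Write $U/\sqrt n=\left(\begin{smallmatrix}a&b\\c&D\end{smallmatrix}\right)$ with $a$ scalar, and $D=D'-\bar acb/(1-|a|^2)$. Then $D'$ is a partial isometry from $b^\perp$ to $c^\perp$. Given $(b,c,D')$, the phase of $a$ is uniform. Rotating it rotates the modified $\Lambda_{11}$, and w.o.p. changes the rest of $\tilde W$ by at most $n^{C\kappa-1/2}$ in operator norm. The diagonal entry of $\tilde W^m$ at position $(1,1)$ is a polynomial in $\Lambda_{11}$ with no constant term. So its mean is $O(mn^{C\kappa-1/2})$. The same holds at every position. Finally $\tr\tilde W^m$ is $O(mn^{3/2})$-Lipschitz in $U$, so it is concentrated.
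\end{proof}

\begin{lemma}\label{l:digits}
For $\tau\leq t\leq1$, w.o.p. $\cI[\tau,t]\lesssim N(t^c+n^{-c})$.
\end{lemma}

\begin{proof}
Condition on $g$ and $\cY$. Consider the following vector fields $Y$ acting on $V$: an orthonormal invariant frame for $U$, and the rotation of each $\Omega_{ij}$ in a singleton row at speed $(1+|U_{ij}|^2)^{-1/2}$. Let $S=\sum Y\otimes Y$ and $R=(S+\lambda)^{-1}$, with $\lambda\leq1$.

Only $O(N(x+n^{-c}))$ entries are paired or have $|U_{ij}|^2<x$. Up to a perturbation of that rank, and conjugation by $\Omega$, we have $S\geq\frac x2(I-\frac12(\rho+\rho'))$. Since $(\rho+\rho')^2=2+W+W^{-1}$, Lemma~\ref{l:angles} gives $\|\lambda R\|^2\lesssim N(\lambda^c+n^{-c})$.

Split the gradient of a test function using $I=RS+\lambda R$. Integrate the first part by parts along the fields $Y$, and the second in the Gaussian noise. Direct differentiation gives $\sum_Y\|(\partial_YS)e\|^2\lesssim\|e\|^2$ for every matrix $e$. By Cauchy--Schwarz, $\|\sum_Y(\partial_YR)Y\|\lesssim n\lambda^{-2}$. The terms $R\sum\partial_YY$ and those coming from the density of the marks are $O(n/\lambda)$. So $\nabla u_t$ is the conditional expectation of a vector whose squared norm is w.o.p.
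\[
O\big(N\lambda^{-4}+N(\lambda^c+n^{-c})/t\big).
\]
Take $\lambda=t^{1/5}$ and integrate, recalling that $L=n^{2\kappa}$.
\end{proof}

\section{A Macroscopic Bound}\label{s:macro}

\begin{proposition}\label{p:macro}
There is an absolute $C$ such that $u\leq Cp^3N$ w.o.p. for every sufficiently small fixed intensity $p>0$.
\end{proposition}

By~\eqref{e:ito} and Lemma~\ref{l:digits} it is enough to bound $u_t(Z_t)$ for a small fixed $t$. Conditioning on $g$ lowers it by at most $n^\kappa$ w.o.p. At time $t$ the logarithm of the Gaussian kernel is $O(n)$-Lipschitz on balls of radius $O(n)$. So replacing $g$ by $I$, and altering $\Omega$ and the marks on $O(n^{0.9})$ rows, changes $u_t(Z_t)$ by $o(N)$. We may therefore assume that $g=I$ and that there are no pairs or special rows. By rotational symmetry $u_t(Z_t)$ is then a function of $U$, the noise and the variables $\bar\Omega y$. It is $O(n)$-Lipschitz in the first two, and each mark changes it by $O(1)$. So it is concentrated, and it suffices to bound its mean.

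Each entry $z$ of $U$ is now seen through an independent observation $o$, which consists of $\Omega(e^{-t}z+\sqrt{1-e^{-2t}}z')$, with $z'$ Gaussian, and the marks. Write $\mathbf o$ for all of these. Then
\begin{equation}\label{e:mean}
Eu_t(Z_t)=N\,I(z;o)-I(U;\mathbf o)+o(N),
\end{equation}
where $I$ is mutual information and $z$ is standard Gaussian in the first term. We will bound $I(U;\mathbf o)$ from below by estimating $U$.

\subsection{Two error functions}
Let $m_1(\lambda)$ be the limiting minimal mean square error per entry in estimating $U$ from $U+\lambda^{-1/2}G$. Let $m_2(\lambda)$ be the minimal mean square error for a standard Gaussian $z$, given $o$ and a Gaussian observation of the same precision $\lambda$. Put $e_i=1/m_i-1-\lambda$.

\begin{lemma}\label{l:m1}
The limit $m_1$ exists, $e_1(\lambda)\lesssim\lambda^2$, and $(1/m_1)'<2$, uniformly on bounded sets.
\end{lemma}

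\begin{proof}
Put $v=1/\lambda$. After Hermitization the observation converges to $z=a+s$, where $a=\pm1$ is symmetric and $s$ is a free semicircular of variance $v$. The posterior mean of $U$ is the gradient of a convex bi-unitarily invariant function. So it applies a bounded monotone function to the singular values. Such functions form a compact set in $L^2$ of the limiting law. Hence the best one is asymptotically $M=E[a\mid z]$, and $m=m_1=1-EM^2$.

By Biane's subordination~\cite{Bia}, $z=\omega+v\omega/(\omega^2-1)$, the density of $z$ is $\Im\omega/\pi v$, and $a$ has conditional weights $v/(2|\omega-a|^2)$. With $w=|\omega|^2+1$, on the support we get
\[
4(\Im\omega)^2=vw-(w-2)^2,\qquad M^2=1-v/w,\qquad z=M(w-1).
\]
Thus $m=E(v/w)$. From $EzM=1$ we have $Ew=2+v-m$. Jensen's inequality now gives $e_1\leq\lambda(1-m)\lesssim\lambda^2$.

Substitute $w=(v+2)/x$ and put $\eta=v/(v+2)^3$. Integrating between the two smallest roots of the cubic,
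\[
m=\frac1{2\pi(v+2)}\int\frac{(vw-(w-2)^2)(2-v/w-v/w^2)}{\sqrt{4\eta x^3-(x-1)^2}}\,dx .
\]
The same integral with numerator $x^k$ equals $\pi F_k$, where $F_k=\sum_j\binom{2j}{j}\binom{3j+k}{2j}\eta^j$. Write $F=F_0$ and define $H$ by $(\eta H)'=F$. Comparing coefficients,
\begin{gather*}
F_1=3F-2H,\qquad 6\eta F_2=F_1-F,\qquad 3F_{-1}=F+2,\\
F_{-2}=F_{-1}-2\eta F_1,\qquad (1-27\eta)F'=6H.
\end{gather*}
With dots for derivatives in $v$, these yield
\[
3m=4+v-\frac{(8+20v-v^2)H+(v-1)^2(v+8)F}{(v+2)^2},\qquad 3(m-v\dot m)=4-\frac{v+8}{v+2}H .
\]
In particular $m$ is $C^1$ and $\dot m=\frac13$ at $v=1$. Differentiating once more and eliminating $F$ and $H$,
\begin{equation}\label{e:ode}
v(1-v)(v+8)\ddot m+2(v^2+8)\dot m+2(1-v)m=2(4-v).
\end{equation}
We must show that $\dot m<2m^2/v^2$.

For $v\leq1$, \eqref{e:ode} gives $m=\frac v2-\sum_{k\geq2}d_kv^k$ with $d_2=\frac1{16}$, $d_3=\frac1{128}$ and
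\[
8(k+1)(k+2)d_{k+1}=(7k^2-7k-2)d_k+(k-2)(k-3)d_{k-1}\qquad(k\geq3).
\]
So all $d_k$ are positive. Writing $m/v=\frac12-d$, we get $\dot m\leq\frac12-2d<2m^2/v^2$. Also $\sum kd_k=\frac16$, so at $v=1$,
\[
m\geq\tfrac12-\tfrac1{16}-\tfrac1{128}-\tfrac14\big(\tfrac16-\tfrac18-\tfrac3{128}\big)>0.425 .
\]

For $v>1$ put $x=v/(1+v)$ and $\zeta=dm/dx$. Then \eqref{e:ode} reads
\[
\frac{v(v-1)(v+8)}{2(1+v)^2}\dot\zeta=\frac{2v^3+8v^2+8}{(1+v)^3}\zeta-3+(v-1)(1-m).
\]
Linear estimation gives $1-m\geq1/(1+v)$. So the right side is positive whenever $\zeta\geq\frac{11}8$, because $6v^3+24v^2-80v+56\geq30v^2-80v+56>0$. Then $\zeta$ would grow at least like $v^3$, contradicting $m\leq1$. Hence $\zeta<\frac{11}8$, and $1-m\leq\frac{11}{8(1+v)}$. With this bound the right side is negative whenever $\zeta\leq\frac45$, which would force $\zeta\to-\infty$. Hence $\zeta>\frac45$. It follows that
\[
m\geq\max\big(0.025+0.8x,\ (11x-3)/8\big)\geq0.83x .
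\]
Since $2(0.83)^2>\frac{11}8$, the claim follows.
\end{proof}

\begin{lemma}\label{l:m2}
There are absolute $C,\lambda_*$ such that, for small $p$ and $t$, $(1/m_2)'\leq2+Cp$ everywhere and $(1/m_2)'\leq2$ for $\lambda\geq\lambda_*$.
\end{lemma}

\begin{proof}
By Gaussian conditioning, passing from $t=0$ to $t>0$ replaces $e_2$ by $h\circ e_2\circ h$, where $h(x)=e^{-2t}x/(1+(1-e^{-2t})x)$. As $0\leq h'\leq1$, we may take $t=0$, so that $|z|$ is known. Let $\psi(s)/s$ be the error for a uniform phase seen at precision $s$, together with its marks. With $\epsilon=1/\lambda$,
\[
m_2=\epsilon^2\int_0^\infty\psi(s)e^{-\epsilon s}ds=\frac\epsilon2+\epsilon^2\ell(\epsilon),
\]
where $\ell$ is the Laplace transform of $\psi-\frac12$. Then $(1/m_2)'\leq2$ if and only if $\ell'\leq2\ell^2$.

Suppose first that $p=0$. The posterior of the phase is von Mises. If its parameter is $y$, its variance is $1-R^2=R/y+R'$, where $R=I_1/I_0$ is the ratio of Bessel functions. Put $x=y^2/4$, $I(x)=I_0(y)=\sum x^k/k!^2$ and $j(x)=R'(y)I_0(y)$. With $\xi_k$ independent Gamma$(k)$ variables, averaging over the observation gives
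\[
\psi(s)=\tfrac12(1-e^{-s})+se^{-s}Ej(s\xi_1).
\]
Hence $m_2=v/2+v^2K(1-v)$, where now $v=1/(1+\lambda)$ and $K(\delta)=Ej(\delta\xi_1\xi_2)$. The required inequality becomes $-K'\leq2K^2$. The product formula for Bessel functions gives
\[
j(x)=\frac1{I(x)}\sum_k\frac{\binom{2k}k}{2(k+1)^2}\frac{x^k}{k!^2}.
\]
The coefficients $\frac12,\frac14,\frac13,\frac58,\dots$ increase from the second onward. So $j-1/(4I)$ is increasing, starting from $\frac14$. As $I'\leq I$, we get $j\geq\frac14(1+1/I)$ and $-j'\leq1/(4I)$. Put $\phi=E[1/I(\delta\xi_1\xi_2)]$. Since $1/I$ is decreasing and $E\xi_1\xi_2=2$,
\[
-K'\leq\phi/2\leq(1+\phi)^2/8\leq2K^2 .
\]

Marks change $m_2$ and $m_2'$ by $O(p)$, because $-m_2'$ is twice the mean squared norm of the posterior covariance. This settles bounded $\lambda$. Without marks $\psi(s)\geq\frac12+c/s$ for large $s$, since $R'(y)\gtrsim y^{-2}$. With $k$ marks the van Trees inequality gives $\psi(s)\geq s/(2s+1+Ck)$. So for small $p$ we still have $\psi(s)\geq\frac12+c/(2s)$ for large $s$. Hence $\ell'<0$ for small $\epsilon$.
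\end{proof}

Let $\lambda_i(m)$ be the inverse of $m_i$, with $\lambda_2(m)=0$ for $m\geq m_2(0)$. Define
\[
s(m)=1+\lambda_1(m)+\lambda_2(m)-1/m .
\]
By the two lemmas, for small $p$ this function is nonincreasing on $(0,m_2(0)]$.

\subsection{Estimating $U$}
\begin{lemma}\label{l:estimate}
If $s>\max(s(m),0)$, then $U$ can be estimated from $\mathbf o$ and $Y=U+s^{-1/2}G_Y$ with mean square error at most $m+o(1)$ per entry.
\end{lemma}

\begin{proof}
Realize $U/\sqrt n$ as the polar part of a Gaussian matrix $G_U$. Generate the noise, phases and marks in $\mathbf o$ entrywise from further Gaussian matrices, which we call \emph{local}.

A \emph{diagram} is a finite simple bipartite graph with one row root and one column root, in which every vertex lies on a simple path between the roots. Each edge carries a centered polynomial in the Gaussian variables at that position. The $(i,j)$ entry of its matrix is the sum, over injective labelings sending the roots to $i$ and $j$, of the product over edges, multiplied by $n^{-1/2}$ for each non-root vertex. The diagram is \emph{serial} if a non-root vertex separates the roots, and \emph{prime} otherwise. Complete the span of diagrams in the norm $\lim E|M_{11}|^2$. Let $\cC$ be the closed span of the prime diagrams. Let $\cG$ be that of the serial diagrams, the Gaussian matrices and their conjugates. We claim:

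\begin{enumerate}
\item[(a)] Entries of elements of $\cG$ are jointly Gaussian in the limit. Entrywise Hermite polynomials of degree at least two in them belong to $\cC$.
\item[(b)] Elements of $\cC$ have the same limiting alternating trace moments as jointly Gaussian matrices with independent entries. A normalized odd product $c_1c_2^*\cdots c_k$ of them is a linear combination of the $c_i$ and of serial diagrams.
\end{enumerate}

In any moment each edge must be repeated, so each non-root vertex lies in at least two factors. For (a), the leading terms are those in which it lies in exactly two. The non-root vertices of a serial diagram form a connected graph, so the serial factors coincide in pairs. This is Wick's formula. A parallel composition is a product with no internal pairings, so it is the corresponding Hermite polynomial, and it is prime.

For (b), consider a normalized trace of $k$ factors, and let $\mu(x)\geq2$ count the factors containing the label $x$. A pattern contributes $O(n^{(k-2-\sum(\mu(x)-2))/2})$. In each factor other than the first and the last, every path between the roots contains a vertex that occurs both earlier and later. So $\sum(\mu(x)-2)\geq k-2$, with equality only if each such factor has exactly one such vertex. In the case of equality, with $k\geq4$, some root $y$ shared by consecutive factors has $\mu(y)=2$. Rotate these factors to the end. They then have exactly one common vertex $x$ which also occurs elsewhere. Following edges from $y$, the two factors agree until $x$ is reached. So in each of them $x$ lies on every path between the roots. As they are prime, $x$ is the other root of both, and they coincide. Remove them and induct. This gives the Wick formula with noncrossing pairings. A series composition is a product with no internal pairings, which gives the second part of (b).

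Both statements extend to square integrable functions by approximation. In particular $U\in\cG$. Call an element \emph{observable} if it can be approximated by functions of $(\mathbf o,Y)$. We use only elements that rotate when $G_U$ and the additive noises are multiplied by a common phase, so all Gaussians below are circularly symmetric. Let $\lambda_1^*$ be the supremum of $\|c\|^{-2}$ over observable $U+c$ with $c\in\cC$ orthogonal to $G_U$. Let $\lambda_2^*$ be the supremum of $\|c\|^{-2}$ over observable $U+c$ with $c\in\cG$ orthogonal to $U$ and the local matrices. The matrix $Y$ qualifies for both.

Take an observation $U+c$ of type $i$ and precision $\lambda$. Let $\phi$ be the optimal estimator from $U+c$ for $i=1$, and the optimal entrywise estimator from $U+c$ and $\mathbf o$ for $i=2$. By (b) or (a) its error is $m_i=m_i(\lambda)$, and
\[
\|\phi\|^2=\langle\phi,U\rangle=1-m_i,\qquad\langle\phi,c\rangle=m_i .
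\]
Therefore $\phi-\lambda m_i(U+c)=m_ie_iU+c'$, where $c'\perp U,c$ and $\|c'\|^2=m_i^2e_i$. This is an observation of precision $e_i(\lambda)$. If $i=1$, then by (b) $c'$ is a combination of $G_U$ and serial diagrams. If $i=2$, then by (a) it is a combination of local matrices and Hermite polynomials of degree at least two. Either way the new observation has the other type, and $c'\perp G_Y$. Combining it with $Y$, we find
\[
\lambda_2^*\geq s+e_1(\lambda_1^*),\qquad\lambda_1^*\geq s+e_2(\lambda_2^*).
\]
If either supremum is infinite the error tends to zero. Otherwise we achieve the error $m^*=\min_im_i(\lambda_i^*)$, and $1/m^*\leq1+\lambda_1^*+\lambda_2^*-s$. Thus $s(m^*)\geq s$. By monotonicity $m^*\leq m$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:macro}]
The derivative of mutual information with respect to the precision of a Gaussian observation is the minimal mean square error~\cite{GSV}. So $I(U;\mathbf o)$ is at least the area between the error curves for $Y$ and for $(\mathbf o,Y)$. Integrating horizontally and using Lemma~\ref{l:estimate},
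\[
\liminf\frac{I(U;\mathbf o)}N\geq\int_0^1(\lambda_1(m)-s(m)^+)\,dm,\qquad I(z;o)=\int_0^1\Big(\frac1m-1-\lambda_2(m)\Big)dm .
\]
By~\eqref{e:mean}, $\limsup Eu_t/N\leq\int_0^1s(m)^-dm$. Now $s(m)=\lambda_2-e_1(\lambda_1)$, while $m_2(0)\geq1-p$ and $|m_2'|\leq4$. So for $m$ near $1$,
\[
s(m)\geq\tfrac14(1-m-p)^+-C(1-m)^2 .
\]
This is nonnegative at $m=1-2p$. By monotonicity $s(m)\geq0$ for all smaller $m$. Hence $\int s^-\lesssim p^3$.
\end{proof}

\section{Comparison of the Two Laws}\label{s:descent}

\subsection{Removing the marks}
\begin{lemma}\label{l:step}
Let $n^{-0.38}\leq p\leq1$. If $u\lesssim p^3N$ w.o.p. at intensity $3p$, then $Q\lesssim p^{3.13}N$ w.o.p. at intensity $p$.
\end{lemma}

\begin{proof}
Let $K=Cp^3N$. Given fresh marks of intensity $p$, let $\hat\Omega$ be $4/p$ times their sum at each site. Given $\Omega$, its values are independent over sites, with mean $\Omega$ and variance $O(1/p)$.

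Start from intensity $p$ or $2p$, and let $K'\geq K$. Consider $e^{O(K')}$ matrices $R$, supported on unmarked sites and determined by $\cO$ and independent randomness. We claim that w.o.p. they all satisfy
\begin{equation}\label{e:linear}
|\langle R,\Omega\rangle|\lesssim\|R\|\sqrt{K'/p}.
\end{equation}
Take $\|R\|=1$. The entries larger than $\sqrt{p/K'}$ contribute at most $\sqrt{K'/p}$, so discard them. For the rest, Bernstein's inequality bounds $\langle R,\hat\Omega-\Omega\rangle$ under the true law. It also bounds $\langle R,\hat\Omega\rangle$ under the reference law, and testing transfers that bound. This proves~\eqref{e:linear}.

Now work at intensity $p$. Let $\tilde\Omega$ be an independent sample from the law of $\Omega$ given $\cO$, and put $M=\Omega\circ\overline{\tilde\Omega}$. The indicator of the marked sites has operator norm $O(pn)$. Apply~\eqref{e:linear} to $\tilde\Omega$ times a net of rank one matrices, with $K'=K+n$. This gives
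\[
\|M\|_\op^2\lesssim p^2N+n/p .
\]
Next add the fresh marks. Let $\mu$ be the new posterior mean of $\Omega$, restricted to the sites that are still unmarked. Taking $R=\mu$ in~\eqref{e:linear} and averaging over the posterior gives $\|\mu\|\lesssim\sqrt{K/p}\lesssim pn$.

There are $O(p^4N^2)$ proper plaquettes with all four sites marked. For the others we may assume by symmetry that $(i,j)$ is unmarked. Then $e^{-p}B_\pi$ is the conditional mean, given $\cO$, of $\mu_{ij}\overline{\hat\Omega}_{il}\hat\Omega_{kl}\overline{\hat\Omega}_{kj}$. Hence
\[
NQ\lesssim p^4N^2+E\big[\|\mu\|\,\|H(\hat\Omega)\|\bigm|\cO\big],\qquad
H(\Omega)_{ij}=\sum_{k,l:\ \pi\text{ proper}}\bar B_\pi\bar\Omega_{il}\Omega_{kl}\bar\Omega_{kj}.
\]
Expand $H(\hat\Omega)-H(\Omega)$ in the independent errors $\hat\Omega-\Omega$. The terms with a single error, at $(i,l)$ or at $(k,j)$, have mean squared norm $O(nNQ/p)$ by Cauchy--Schwarz. In all other terms the errors determine the site of $(k,l)$, so they contribute $O(NQ/p^3)$, which is smaller. Finally $|H(\Omega)_{ij}|$ is at most $3n$ plus the mean of $|(MM^*M)_{ij}|$ over $\tilde\Omega$. Also $E[\|MM^*\|^2\mid\cO]=NQ+O(n^3)$. Altogether
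\[
NQ\lesssim p^4N^2+pn\big((p^2N+n/p)(NQ+n^3)\big)^{1/2}.
\]
So $Q\lesssim p^4N+p^2n^{3/2}+p^{1/2}n$, which is $O(p^{3.13}N)$ for $p\geq n^{-0.38}$.
\end{proof}

\begin{proposition}\label{p:sublinear}
At intensity zero, $Q\leq n^{0.82}$ and $u\leq n^{0.83}$ w.o.p.
\end{proposition}

\begin{proof}
Proposition~\ref{p:macro} supplies the hypothesis of Lemma~\ref{l:step} for a small fixed $p$. Suppose the hypothesis holds for some $p$. Take $x=p^{-0.001}$ in~\eqref{e:weights}. The sum there is at most $p^4N$ w.o.p. If $p\geq n^{-c/4}$, with $c$ from Lemma~\ref{l:digits}, apply that lemma and~\eqref{e:hsi} with $t=p^{4/c}$. Otherwise apply~\eqref{e:hsi} with $t=\tau$. In both cases $\log(1/t)\leq p^{-0.001}$, as $p$ and $\kappa$ are small. So $u\lesssim p^{3.127}N$ at intensity $p$, and hence at every lower intensity.

This is the hypothesis for $\max(p^{1.04},n^{-0.38})$, with a better constant. After $O(\log\log n)$ steps we reach $p\leq3n^{-0.38}$, where $Q\lesssim n^{0.811}$. Jensen's inequality carries this to intensity zero, and~\eqref{e:QtoU} bounds $u$.
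\end{proof}

\subsection{The conditional mean of a plaquette}
\begin{proposition}\label{p:sharp}
With no pairs and no marks, w.o.p. $N^{-1}\sum_{\pi\text{ proper}}|B_\pi+(Z_\tau)_\pi/n|^2\lesssim n^{-0.05}$.
\end{proposition}

\begin{proof}
Consider the models with no pairs, intensity zero and $r$ special rows. Let $K_r\in[1,n^{0.82}]$ bound $Q$ w.o.p. in all of them. For rows $i\neq k$ let $a_{ik}$ be the norm of the matrix $(B_\pi+(Z_\tau)_\pi/n)_{j\neq l}$.

Suppose $k$ is not special, and add one mark to each entry of rows $i$ and $k$. Under the reference law the variables $y_{ij}\bar y_{kj}$ are independent and uniform. The quadratic form $\sum_{j\neq l}\bar B_\pi y_\pi$ has true conditional mean $4^{-4}\sum_{j\neq l}|B_\pi|^2$. By testing, the Hanson--Wright inequality and~\eqref{e:QtoU},
\begin{equation}\label{e:amax}
a_{ik}\lesssim n^{7\kappa}K_{r+2}.
\end{equation}
We claim also that, for any fixed $\lfloor n^{0.9}\rfloor$ disjoint pairs $b$ of non-special rows, w.o.p.
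\begin{equation}\label{e:matching}
\sum_b\min(a_b,a_b^2)\lesssim n^{0.84}.
\end{equation}
Grant this and average over the choice of pairs. With~\eqref{e:amax} we get
\[
N^{-1}\sum a_{ik}^2\lesssim n^{7\kappa-0.06}K_{r+2}+rn^{14\kappa-1}K_{r+2}^2+r^2\lesssim n^{-0.05}K_{r+2}+r^2 .
\]
As $\sum_\pi|(Z_\tau)_\pi|^2\lesssim N^2$, we may take $K_r\lesssim1+n^{-0.05}K_{r+2}$. Seventeen iterations give $K_2\lesssim1$, and the case $r=0$ is the proposition.

To prove~\eqref{e:matching}, use the model in which the pairs $b$ are blocks, with $\tau^4$ in place of $\tau$. Its matrix $V$ can simulate the unpaired model. Replace the phases in the paired rows by independent uniform phases $\Phi$, then apply a fresh scaling and fresh noise to get $Z_\tau$. For $b=\{i,k\}$ write $V_{ij}\bar V_{kj}=w_j\rho_j$ with $w_j\geq0$ and $|\rho_j|=1$. In the simulated model $\Omega_\pi=\Phi_\pi\bar\rho_j\rho_l$. Let $C_b$ have entries $C_\pi=(B_\pi+(Z_\tau)_\pi/n)/\max(1,a_b)$, and put
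\[
T=\sum_bT_b,\qquad T_b=\Re\sum_{j\neq l}\bar C_\pi\big(\Phi_\pi\bar\rho_j\rho_l+(Z_\tau)_\pi/n\big).
\]
Given the simulated $\cO$, the mean of $T$ is $\sum\min(a_b,a_b^2)\geq\sum\|C_b\|^2$. So it suffices to show that w.o.p.
\begin{equation}\label{e:T}
T\leq\tfrac12\sum_b\|C_b\|^2+2n^{0.84}.
\end{equation}

Suppose first that $V$ has law $\sigma$. Condition on its moduli, assumed regular, on its unpaired rows, and on typical auxiliary randomness. This fixes $Z_\tau$ and the $C_b$. The pairs are now independent, and in each of them $\rho$ is uniform conditioned on $\sum w_j\rho_j=0$. Fourier inversion, with Bessel functions $J_0$ and $J_1$, gives
\[
E\bar\rho_j\rho_l=-\frac{\int_0^\infty J_1(w_jx)J_1(w_lx)\prod_{m\neq j,l}J_0(w_mx)\,x\,dx}{\int_0^\infty\prod_mJ_0(w_mx)\,x\,dx}
=-\frac{w_jw_l}n\big(1+O(n^{-0.3})\big).
\]
Indeed both integrals are dominated by $x\lesssim n^{\kappa-1/2}$. There $J_1(wx)$ is close to $wx/2$, and the products are close to $\exp(-x^2\sum w_m^2/4)$. So $|ET_b|\lesssim n^{-0.3}$.

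Split the columns into three groups with nearly equal sums of $w_j^2$. By the same local limit estimate, the $\rho_j$ in any two groups have bounded density with respect to the uniform law. So by Hanson--Wright, $T_b$ has subexponential norm $O(\|C_b\|)$. Hence~\eqref{e:T} holds, with $n^{0.84}$ to spare, except with probability $\exp(-cn^{0.84})$.

Now write the observation of the paired model as $g'V'$. By Proposition~\ref{p:sublinear} and Lemma~\ref{l:decomp}, passing from $\sigma$ to the law of $V'$ costs a factor $\exp(O(n^{0.83}))$ w.o.p. So the bound holds w.o.p. when $V'$ drives the simulation. Finally $\|V'-V\|\leq\tau^{4/3}$, whereas the fresh noise has size $\tau^{1/2}$ and $\min|V_{ij}|\geq e^{-n^\kappa}$ w.o.p. We can therefore couple the two simulations so that w.o.p. they produce the same $Z_\tau$ and nearly the same $T$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:compare}]
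Take no pairs and no marks. Let $\cK_0$ be $\cK$ with $\Omega_\pi$ replaced by $-Z_\pi/n$. By Lemma~\ref{l:decomp} it is an $n^C$-Lipschitz function of $Z$ near typical points. By Proposition~\ref{p:sharp}, $\|\bar\cK-\cK_0(Z_\tau)\|\leq n^{-0.02}$ w.o.p. At proper plaquettes, $\cT[-Z_\pi/n]+\cT_0$ has entries
\[
Z_{ij}Z_{kl}\big(1-|Z_{il}|^2|Z_{kj}|^2\big)/N,
\]
and its other entries are negligible. So $\|\cK_0\|\lesssim1$ w.o.p., and by regularity $\|\cK_0\|_\op\leq n^{-0.05}$. It follows that $\|\bar\cK^TG\|\lesssim1$ w.o.p. By~\eqref{e:score}, $\cI[n^{-C},\infty]\lesssim\log n$.

For $t\leq n^{-C}$, with $C$ large, write $\bar\cK$ in~\eqref{e:score} as $\cK_0(Z_t)$ plus an error of norm $O(n^{-0.02})$. Since $E[G\mid Z_t]=\sqrt{1-e^{-2(t-\tau)}}(Z_t-\frac12\nabla u_t)$,
\[
\|\nabla u_t\|\leq\tfrac12\|\nabla u_t\|+Cn+n^{-0.01}(t-\tau)^{-1/2}.
\]
This range contributes $o(1)$. Hence $\cI[\tau,\infty]\leq C\log n$ w.o.p.

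In the reversed process, switch off the drift $\nabla u_t$ when its energy reaches $C\log n$. By Girsanov's theorem, the resulting law and the stationary law have densities with respect to each other whose second moments are at most $n^C$. So the law $\mu$ of $Z_\tau$ satisfies
\begin{equation}\label{e:girsanov}
\gamma(F)\leq n^C\mu(F)^{1/2}+\epsilon_n,\qquad\mu(F)\leq n^C\gamma(F)^{1/2}+\epsilon_n
\end{equation}
for all Borel $F$, where $\epsilon_n$ denotes quantities at most $\exp(-n^{\kappa-o(1)})$.

Fix $h$ so large that, for regular $V$, the pair $(g,V)$ is $(h-1)$-good with probability at least $\frac12$. Let $F_E$ be the set of $gV$ with $(g,V)$ $h$-good and $|V|^2/n\in E$. By Lemma~\ref{l:decomp}, $\gamma(F_E)\asymp c_nP(X\in E,\ X\text{ regular})$. The same lemma gives, with $\delta=\exp(-n^{\kappa/2})$,
\[
\mu(F_E)\leq P(X^u\in E^\delta)+\epsilon_n,\qquad P(X^u\in E)\leq2\mu(F_{E^\delta})+\epsilon_n .
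\]
Taking $E=\mn$ shows that $n^{-C}\leq c_n\lesssim1$. Both inequalities now follow from~\eqref{e:girsanov}.
\end{proof}

\section{Exact Solutions}\label{s:exact}

If $\varsigma$ were often tiny, a typical $U$ would lie on a long line of nearly unitary matrices with the same moduli. We show that the direction of such a line must be sparse, and then that it cannot be sparse.

\subsection{Sparse perturbations}
\begin{lemma}\label{l:sparse}
Fix $b,q>0$, put $\delta=n^{-b/4}$ and $\zeta=b/100$, and let $\epsilon>0$ be small. With probability $1-\exp(-n^c)$, for some $c>0$, the following holds. Let the entries of $A$ be real multiples of those of $U$, bounded by $\log n$. Suppose $\|A\|\geq n^{-q}$ and each row and column has at most $\delta n$ nonzero entries. Then there are $B$, obtained from $A$ by setting some entries to zero, and $B'=f(BB^*)B$ with $0\leq f\leq1$, such that
\[
\|B'\|_\op\leq n^{1/2-\zeta}\log n,\qquad\langle B'U^*,AU^*-UA^*\rangle\gtrsim n^{1-\epsilon}\|A\|^2 .
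\]
\end{lemma}

\begin{proof}
Let $\fa(r)$ be the sum of $|A_{ij}|^2$ over the entries of modulus at most $r$. Choose $r$ to maximize $r^{-\epsilon'}\fa(r)$, with $\epsilon'$ small in terms of $\epsilon$ and $q$. Then $r\geq n^{-q-2}$, $\fa=\fa(r)\geq n^{-\epsilon}\|A\|^2$ and $\fa(r/\log n)=o(\fa)$. Get $B$ by deleting the entries below $r/\log n$. It has at most $kn^{2\epsilon}$ nonzero entries, where $k=\fa/r^2\in[1,\delta N]$. Put $\rho=rn^{1/2-\zeta}$. Let $f$ be a smooth cutoff, equal to $1$ below $\rho^2/2$ and to $0$ above $\rho^2$. In the union bounds below, $r$ and $\fa$ are rounded to a grid of polynomial size.

First we show that $\|B'\|^2\geq c_0\fa$ for a small absolute $c_0$. If not, $B$ is within $\sqrt{c_0\fa}$ of a matrix of rank $\varrho$, with $1\leq\varrho\leq kn^{3\zeta-1}$. By~\cite{FKV}, projecting $B$ onto the span of suitable $s$ of its rows adds at most $10\varrho\|B\|^2/s$ to the best squared error at rank $\varrho$. The same holds for columns. Take $s=\lceil kn^{4\zeta-1}\rceil$. Then $B$ is within $3\sqrt{c_0\fa}$ of a product of $s$ sparse columns, an $s\times s$ matrix and $s$ sparse rows.

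Such products have $O(s\delta n+s^2)=O(k\delta n^{8\zeta})$ parameters. By Warren's bound on sign patterns~\cite{War}, those of polynomial norm meet only $e^{o(k)}$ cells of a grid of polynomial mesh. So $\|B-F\|^2\leq10c_0\fa$ for one of $e^{o(k)}$ deterministic matrices $F$. Put $w=\min(|F|,r)$ entrywise, so that $\|w\|^2\geq\fa/2$. Since $B_{ij}\in\mathbb RU_{ij}$,
\[
\sum w_{ij}^2\Big(\frac{\Im(U_{ij}\bar F_{ij})}{|F_{ij}|(1+|U_{ij}|)}\Big)^2\leq10c_0\fa .
\]
The left side has mean $\gtrsim\fa$, and its square root is $2r$-Lipschitz in $U$. So this event has probability $e^{-ck}$, and the union bound succeeds.

Next, for fixed $B$, the variable $\langle B'U^*,UB^*\rangle$ has mean zero and Lipschitz constant $2\sqrt n\rho\|B\|$. It exceeds $c_0n\fa/4$ with probability at most $\exp(-ckn^{2\zeta-\epsilon})$. A fine net for $B$ has $\exp(O(kn^{2\epsilon}\log n))$ points, so this bound holds for all $B$ at once. Finally $\langle B'U^*,BU^*\rangle\geq n\|B'\|^2$, and replacing $B$ by $A$ costs $o(n\|B'\|\sqrt\fa)$.
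\end{proof}

\subsection{The smallest singular value}
\begin{proof}[Proof of Theorem~\ref{t:singular}]
We may assume that $a$ is small. Put $\ell=n^a$, $P=\lfloor\ell^{1/4}\rfloor$, $T=\sqrt P$ and $M=e^T$. For real matrices $\eta^1,\dots,\eta^p$ define
\[
c(\eta^1,\dots,\eta^p)_{ik}=\sum_jU_{ij}\bar U_{kj}\prod_m(\eta^m_{ij}-\eta^m_{kj}).
\]
Adding a \emph{gauge} $x_i+y_j$ to $\eta$ does not change $c(\eta)$. Up to a power of $n$, $\varsigma$ is the minimum of $\|c(\theta)\|$ over unit $\theta$ orthogonal to the gauges. We suppose $\varsigma\leq e^{-\ell}$, discard events of total probability at most $n^{-q}$, and reach a contradiction. In particular we assume $n^{-q-3}\leq|U_{ij}|^2\leq\log^2n$.

\emph{Step 1: derivatives.} Perturb the form $\|c(\theta)\|^2$ by $e^{-2\ell}$ times a fixed form with distinct eigenvalues in $[0,1]$. Its lowest eigenvalue $\lambda$ is then simple almost everywhere. Let $\theta(U)$ be a unit eigenvector. Let $F$ be the array of all $k$-fold derivatives of $\theta$, or of $c(\theta)$, along the standard invariant vector fields, where $k\leq2P$.

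The orbits of these fields are circles. Along one of them, the entries of $F$ are linear in $\theta$. Their coefficients are rational in $(U,\bar U,\lambda)$, of degree $n^{O(1)}$, with a common denominator. So they span a space of dimension $n^{O(1)}$ of functions with $n^{O(1)}$ intervals of monotonicity. Hence the curve $F$ has length at most $n^Cx$ inside the ball of radius $x$, and
\[
P(\|F\|\leq x,\ \|\nabla F\|>Mx)\leq n^C/M .
\]
We may therefore assume that $\|\nabla^k\theta\|\leq M^k$ and $\|\nabla^kc(\theta)\|\leq M^{k+1}e^{-\ell}$ for $k\leq2P$.

\emph{Step 2: a line of unitary matrices.} First suppose that $c(\eta)=0$ identically near $U$, and call such a function $\eta$ \emph{null}. Then $\eta\circ U=HU$ with $H$ Hermitian. Let $\partial_\eta$ be the derivative along $\ii HU$, so that
\begin{equation}\label{e:leibniz}
\partial_\eta c(\eta^1,\dots,\eta^p)=\ii\,c(\eta,\eta^1,\dots,\eta^p)+\sum_mc(\eta^1,\dots,\partial_\eta\eta^m,\dots,\eta^p).
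\end{equation}
We have $\tr Hc(\eta')=0$ for every real $\eta'$. Differentiate $c(\eta)=0$ along $\ii H'U$, with $H'$ Hermitian, and take the trace against $H$. This gives
\[
\Re\tr H'\big((\eta\circ\eta\circ U)U^*-nH^2\big)=0 .
\]
As $H'$ is arbitrary, $c(\eta,\eta)=0$. By polarization $c(\eta,\eta')=0$ for all null $\eta,\eta'$. By~\eqref{e:leibniz}, $\partial_\eta\eta'$ is again null. By induction all $c(\eta^1,\dots,\eta^p)$ vanish on null functions.

For our $\theta$ run the same computation, defining $H$ as the Hermitian part of $(\eta\circ U)U^*/n$. For $p\leq P$ it writes $c(\theta,\dots,\theta)$ and its first derivatives as combinations of the derivatives of $c(\theta)$ of order at most $2P$. The coefficients have total size at most $(nM)^{CP^2}\leq e^{\ell/3}$.

Let $d_\pi=\theta_{ij}-\theta_{il}+\theta_{kl}-\theta_{kj}$. Multiply $\theta$ by a constant, at most $n$, so that $\max|d_\pi|=1$ at our point. Then $|\theta_{ij}|\leq1$. Put $U_t=e^{\ii t\theta}\circ U$, with the exponential taken entrywise. By Taylor's formula, for $|t|\leq T$,
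\begin{equation}\label{e:line}
U_tU_t^*-nI\text{ and its first derivatives in }U\text{ are }O(e^{-P}).
\end{equation}

\emph{Step 3: the direction is sparse.} For a tangent vector $\xi$ put $\mathcal N\xi=\ii(\nabla_\xi\theta)\circ U$, and extend $\mathcal N$ complex-linearly to $\mathbb C^N$. Let $W_t$ be the operator $W$ at $U_t$, conjugated by entrywise multiplication by $e^{\ii t\theta}$. By~\eqref{e:line}, $e^{\ii t\theta}\circ(\xi+t\mathcal N\xi)$ is tangent to the unitary group at $U_t$. Also $\rho'\mathcal N\xi=-\mathcal N\xi$. So, up to errors $e^{-P/2}$ which we omit,
\[
W_t(I+t\mathcal N)=W_0+t\mathcal N .
\]
In particular $(W_t-I)(I+t\mathcal N)=W_0-I$. By Lemma~\ref{l:angles}, $I+t\mathcal N$ has only $O(Nn^{-1/10})$ singular values below $1/n$. Since $W_t$ is unitary we also get
\[
(I+s\mathcal N)^*\,\frac{I-W_s^*W_t}{t-s}\,(I+t\mathcal N)=(I-W_0^*)\mathcal N .
\]
Take $m\asymp T^{1/4}$ times $t_i\in[0,T-1]$ with spacing $T^{3/4}$, and put $s_i=t_i+1$. The right side above does not depend on $s$ or $t$. So the $m\times m$ block matrix with blocks $(I-W_{s_i}^*W_{t_j})/(t_j-s_i)$ is within $e^{-P/3}$ of a matrix of rank at most $2N$. Its off-diagonal part has operator norm $O(T^{-3/4}\log n)$. Each diagonal block has operator norm at most $2$ and squared norm $\eta N$, where
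\[
\eta=N^{-2}\sum_\pi|U_{il}U_{kj}|^2|e^{\ii d_\pi}-1|^2 .
\]
So each diagonal block has at least $\eta N/8$ singular values above $\sqrt{\eta/2}$. This forces $\eta\lesssim T^{-1/4}$.

Few entries of $U$ are small. Hence the average of $|d_\pi|$ is at most $n^{-b}$, for some $b>0$ with $n^b\leq T$. Choose the gauge which minimizes $\sum|\theta_{ij}|$. This keeps $U_t$ nearly unitary. Comparison with the gauges that vanish on one row and one column gives $\sum|\theta_{ij}|\leq Nn^{-b}$. Zero is a median of each row and column, which gives $\frac14\leq\max|\theta_{ij}|\leq4$.

\emph{Step 4: the direction is not sparse.} Let $\delta=n^{-b/4}$. At most $\delta^2N$ entries have $|\theta_{ij}|\geq n^{-b/2}$. Let $R$ and $S$ be the sets of rows and of columns containing more than $\delta n$ of them, so $|R|,|S|\leq\delta n$. Let $\mathcal D=(R\times S)\cup(R^c\times S^c)$. Put
\[
\fm(x)=\sum|U_{ij}|^2\,\mathbf 1(|\theta_{ij}|\geq x).
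\]
Let $v\geq n^{-b/2}$ maximize $x^k\fm(x)$, where $k=8(q+6)/b$, and write $\fm=\fm(v)$. Then $v\geq n^{-b/8}$, $\fm\gtrsim n^{-q-3}$, and $\fm(x)\leq(v/x)^k\fm$ for $x\geq n^{-b/2}$.

Fix a smooth even cutoff $0\leq\chi\leq1$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. For $x\leq v$ let
\[
\phi(y)=\operatorname{sign}(y)(1-\chi(4y/x))\chi(y/8)=\int\hat\phi(t)e^{\ii ty}dt,\qquad A=\phi(\theta)\circ U .
\]
Here $\int|\hat\phi|\lesssim\log n$ and $\int|t\hat\phi|\lesssim1/x$. For $n^{-b/2}\leq\omega\leq x/16$, split $U_t-U=\Delta_t'+\Delta_t$ with $\Delta_t'=\chi(\theta/\omega)\circ(U_t-U)$. The Fourier transforms of all these cutoffs are negligible beyond $T/2$. By Fourier inversion and~\eqref{e:line}, $\|\Delta'_t\|_\op\lesssim\omega|t|\sqrt n$ and $\|\Delta_t\|_\op\lesssim\sqrt n$.

Integrate $U_tU_t^*-nI$ against $\hat\phi$. The function $\phi(y-y')-\phi(y)-\phi(-y')$ vanishes for $|y|,|y'|\leq x/8$. So the term $\Delta'_t\Delta_t'^*$ drops out, and the mixed terms involve only entries of $\Delta_t$ with $|\theta_{ij}|>x/8$. Thus
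\begin{equation}\label{e:filtered}
\|AU^*-UA^*+\Xi\|\lesssim\frac\omega x\sqrt{n\,\fm(x/8)},\qquad\Xi=\int\hat\phi(t)\Delta_t\Delta_t^*\,dt .
\end{equation}
The trace norm of $\Xi$ is $O(\fm(\omega)\log n)$. We also use the standard bound $O(\sqrt{\delta n\log n})$ on the operator norms of all $\delta n\times\delta n$ submatrices of $U$.

Let $x$ be a constant multiple of $v$ and $\omega=xn^{-3\epsilon}$, with $\epsilon$ small in terms of $\zeta/k$. Apply Lemma~\ref{l:sparse} to the restriction $A_{\mathcal D}$, unless this is already smaller than $n^{-q-3}$, and pair~\eqref{e:filtered} with $B'U^*$. The matrix $B'$ is supported on $\mathcal D$, so it is orthogonal to $A-A_{\mathcal D}$. That difference is supported on the rows $R$ and the columns $S$, while $B$ is sparse. So the submatrix bound controls $\langle B'U^*,U(A-A_{\mathcal D})^*\rangle$. We obtain
\[
n^{1-\epsilon}\|A_{\mathcal D}\|^2\lesssim n\,\fm\,\big(n^{-3\epsilon}+\sqrt{\delta\log n}+n^{3k\epsilon-\zeta}\log^2n\big).
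\]
Hence, at every level which is a constant multiple of $v$, the entries in $\mathcal D$ have mass $O(n^{-2\epsilon}\fm)$. After transposing if necessary, the rows $R$ carry at least $\fm/3$ of the mass $\fm(v)$.

Now take $x=v$ and $\omega=\eta_0v$, with $\eta_0$ a small constant. Restrict~\eqref{e:filtered} to $R\times R^c$. Rows of $A$ outside $R$ are sparse, so $UA^*$ contributes $o(\sqrt{n\fm})$. Every product in $\Xi$ has one factor in $\mathcal D$, so $\Xi$ contributes $o(\sqrt{n\fm})$ as well. Write $U_i$ for the rows of $U$ and $\mathcal L$ for the span of those in $R$. We conclude that
\begin{equation}\label{e:dist}
\sum_{i\in R}\operatorname{dist}(\phi(\theta_i)\circ U_i,\mathcal L)^2\lesssim\eta_0^2\,\fm .
\end{equation}

By concentration and a net of size $e^{o(n)}$, we may assume the following for all $R$ with $|R|\leq\delta n$ and all $i\in R$. If $w\in\mathcal L$ and $\langle w,U_i\rangle=0$, then the vector with entries $\Im(w_j\bar U_{ij})/|U_{ij}|$ has norm $\gtrsim\|w\|$. Also any half of the entries of $U_i$ have mass $\gtrsim n$. By the first property, the distance in~\eqref{e:dist} is $\gtrsim\min_{y\in\mathbb R}\|(\phi(\theta_i)-y)\circ U_i\|$. Zero is a median of $\phi(\theta_i)$, so by the second property this is $\gtrsim\|\phi(\theta_i)\circ U_i\|$. The left side of~\eqref{e:dist} is therefore $\gtrsim\fm$. For small $\eta_0$ this is a contradiction.
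\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Let $E$ be the set of matrices in $\mn$ that are not unistochastic, and let $\delta=\exp(-n^c)$ be as in Theorem~\ref{t:compare}. By the inverse function theorem, every doubly stochastic matrix within $n^{-C}\varsigma^2$ of $X^u$ is unistochastic. So $X^u\in E^\delta$ implies $\varsigma\leq\exp(-n^{c/2})$. By Theorem~\ref{t:singular} this has probability smaller than any power of $n$. By Theorem~\ref{t:compare}, so does the event $X\in E$.
\end{proof}

\end{document}
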